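\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\mst}{\operatorname{mst}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Reach}{\operatorname{Reach}}
\newcommand{\val}{\operatorname{val}}

\begin{document}
\title{Survivable-network design with any fixed connectivity\\ in planar and minor-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Suppose we are given a graph with edge costs and a requirement $r(u,v)\in\{0,\dots,k\}$ for each pair of vertices. We must buy edges, paying for every copy, so that each pair $u,v$ is joined by $r(u,v)$ edge-disjoint paths. In planar graphs, approximation schemes were known for $k=1$, and for $k\le3$ when the requirements have the form $\min\{r(u),r(v)\}$.

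We give an efficient polynomial-time approximation scheme for every fixed $k$ and arbitrary pairwise requirements. It works in planar graphs and in all graphs that exclude a fixed minor. Its main ingredient is a light spanner that is new in minor-free graphs even for the Steiner tree problem.

When the requirements have the form $\min\{r(u),r(v)\}$ and their nonzero values are within a fixed factor of each other, we also remove the dependence on $k$.
\end{abstract}

\section{Introduction}

A network survives the failure of $j-1$ links between two sites exactly when it joins them by $j$ edge-disjoint paths. An instance of {\em survivable-network design} consists of an undirected graph $G$, nonnegative edge costs $c$, and an integer requirement $r(u,v)\ge0$ for each pair of distinct vertices. A solution contains $r(u,v)$ edge-disjoint $u$-to-$v$ paths for every pair, and we seek a cheapest one. Following Borradaile and Klein~\cite{BK}, we study the {\em relaxed} version, in which an edge may be bought several times. In the {\em strict} version it may be bought only once.

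If $r(u,v)=\min\{r(u),r(v)\}$ for numbers $r(v)$ attached to the vertices, we speak of {\em vertex requirements}. When the largest requirement is~1, vertex requirements give the Steiner tree problem and pairwise requirements give the Steiner forest problem. In general graphs the problem is APX-hard and has a 2-approximation, due to Jain~\cite{Jain}. A {\em polynomial-time approximation scheme} (PTAS) finds a solution within $1+\epsilon$ of optimal for every fixed $\epsilon>0$. It is {\em efficient} if the degree of its running time does not depend on $\epsilon$.

\paragraph{Planar graphs}
Borradaile, Klein and Mathieu~\cite{BKM} gave an efficient PTAS for Steiner tree. Borradaile and Klein~\cite{BK} extended it to vertex requirements in $\{0,1,2\}$, with running time $O(n\log n)$, and Borradaile and Zheng~\cite{BZ} reached $\{0,1,2,3\}$. As far as we know, no scheme was known for larger requirements. For pairwise requirements we know of schemes only for Steiner forest~\cite{BHM,EKM}. For the strict {\em spanning} problem, Berger and Grigni~\cite{BG} handle connectivity two, and Neuwohner, Traub and Zenklusen~\cite{NTZ} handle higher connectivity with unit costs.

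\paragraph{Beyond planarity}
The schemes of~\cite{BKM,BK} extend to bounded genus~\cite{BDT}. They begin with a light subgraph whose construction depends on the embedding. In minor-free graphs, light spanners were known for the traveling salesman problem~\cite{BLW} and its subset version~\cite{CFKL}, but not for Steiner tree. Le~\cite{Le} recently gave the first PTAS for Steiner tree in these graphs, through a random embedding into treewidth $O(\log n/\epsilon)$. That scheme is randomized, and the degree of its running time grows with $1/\epsilon$.

\subsection{Summary of new results}

Let $|I|$ be the size of the input, and let $\st(Q)$ be the minimum cost of a tree of $G$ containing $Q$. Planar graphs are $K_5$-minor-free, so all our results apply to them.

\begin{theorem}\label{thm:main}
There is an algorithm that, given $\epsilon>0$ and an instance of relaxed survivable-network design on a $K_h$-minor-free graph with pairwise requirements at most $k$, finds a solution of cost at most $1+\epsilon$ times optimal. It runs in time $f(h,k,\epsilon)\,|I|^{O_h(1)}$ for some function $f$.
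\end{theorem}

To our knowledge this is new in planar graphs for vertex requirements with $k\ge4$ and for pairwise requirements with $k\ge2$. In minor-free graphs it is new for every $k$, including Steiner tree and Steiner forest. It rests on a spanner that serves all requirement functions at once.

\begin{theorem}\label{thm:spanner}
Given a connected $K_h$-minor-free graph $G$, a vertex set $Q$, $k$ and $\epsilon$, one can find in time $f(h,k,\epsilon)\,|I|^{O_h(1)}$ a subgraph $S$ of cost at most $f(h,k,\epsilon)\st(Q)$ with the following property. For any requirements of value at most $k$ on the pairs of $Q$, some solution of cost at most $1+\epsilon$ times optimal uses only edges of $S$.
\end{theorem}

For vertex requirements, only the spread of the values matters.

\begin{theorem}\label{thm:ratio}
For vertex requirements whose nonzero values are within a factor $R$ of each other, the running time in Theorem~\ref{thm:main} can be replaced by $f(h,R,\epsilon)\,|I|^{O_h(1)}$. In particular, $\{0,k\}$-edge connectivity has an efficient PTAS when $k$ is part of the input.
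\end{theorem}

\subsection{Organization}

Section~\ref{sec:basics} collects the tools that we cite and shows that the branch points of an optimal solution lie, on average, close to the terminals. Section~\ref{sec:large} gives the short reduction from Theorem~\ref{thm:ratio} to Theorem~\ref{thm:main}. In Section~\ref{sec:framework} we state a Structure Theorem and a result on bounded treewidth, and derive Theorems~\ref{thm:spanner} and~\ref{thm:main} from them. The Structure Theorem is proved in Section~\ref{sec:structure}. The dynamic program for bounded treewidth is in Section~\ref{sec:dp}.

\section{Basics}\label{sec:basics}

We assume that $G$ is connected and simple and has positive integer costs; edges of cost zero can be bought as often as needed and contracted. We write $d$ for distance in $G$, $\mst(X)$ for the cost of a minimum spanning tree of $X$ in the metric $d$, and $\opt$ for the optimal cost. In a multigraph $H$, $\delta(S)$ is the set of edges leaving $S$, and $\Gamma(S)$ is the set of neighbors of $S$ outside $S$. The maximum number of edge-disjoint $u$-to-$v$ paths is $\lambda_H(u,v)$, with $\lambda_H(u,u)=\infty$. The relation $\lambda_H\ge j$ is an equivalence, and we call its classes {\em $j$-classes}.

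Let $0<\epsilon<1$. A {\em constant} may depend on $h$, $k$ and $\epsilon$. A computation is {\em efficient} if its running time is a constant times $|I|^{O_h(1)}$. Walking around a tree $T$ shows that
\begin{equation}\label{eq:pack}
\text{if $t\ge2$ vertices of $T$ are pairwise more than $\rho$ apart, then } t\rho<2c(T).
\end{equation}

\subsection{Minor-free basics}

In the next four theorems $G$ is $K_h$-minor-free.

\begin{theorem}[\cite{KPR,FT}]\label{thm:kpr}
There is $\beta=\beta(h)$ such that, for every $\Delta>0$, $V(G)$ has a random partition with the following properties. Vertices in the same class are within distance $\Delta$ in $G$, and any $u,v$ are separated with probability at most $\beta d(u,v)/\Delta$.
\end{theorem}

Consider a totally ordered partition of $V(G)$ into {\em parts}. For a part $X$, let $\Reach_t(X)$ be the set of parts $Y$ that are joined to $X$ by a path of length at most $t$ meeting no part earlier than $Y$. Note that $X\in\Reach_t(X)$.

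\begin{theorem}[Bourneuf and Pilipczuk~\cite{BP}]\label{thm:wcol}
Given $\rho>0$, one can find in polynomial time an ordered partition into parts of diameter at most $\rho$ such that, for every $t>\rho$ and every part $X$, $|\Reach_t(X)|$ is bounded by a function of $h$ and $t/\rho$.
\end{theorem}

\begin{theorem}[Cohen-Addad, Filtser, Klein and Le~\cite{CFKL}]\label{thm:subset}
Given $X\subseteq V(G)$, one can find in polynomial time a subgraph of cost at most $C_0(h,\epsilon)\st(X)$ that preserves all distances between vertices of $X$ within a factor $1+\epsilon$.
\end{theorem}

\begin{theorem}[Demaine, Hajiaghayi and Kawarabayashi~\cite{DHK}]\label{thm:contract}
Given $p\ge2$, one can partition $E(G)$ in polynomial time into $p$ sets such that contracting any one of them leaves treewidth $O_h(p)$.
\end{theorem}

\subsection{Edge-connectivity basics}

A {\em weighting} $x$ gives a nonnegative rational capacity to each pair of points in a finite metric space. Its cost is $\sum x(u,v)d(u,v)$, and $\lambda_x$ denotes minimum cut values. We use two standard facts; see~\cite{GB}. The first is Mader's theorem~\cite{Mader}, applied to an Eulerian multiple of $x$.
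\begin{enumerate}[(W1)]
\item Any point can be {\em split off}: there is a weighting of the remaining points that costs no more and has the same values of $\lambda$ between them.
\item If every cut of a weighting $x$ of $A$ has capacity at least $a$, then $\mst(A)\le 2c(x)/a$.
\end{enumerate}

Fix a set $Q$ of {\em terminals} containing all vertices with a positive requirement. A {\em network} is a multigraph $H$ whose vertices are the terminals and some further vertices, called {\em junctions}. Every junction has a {\em location} in $V(G)$, and a terminal is its own location. An edge $uv$ has length $d(u,v)$, the distance between the two locations, and $c(H)$ is the total length. The network is {\em feasible} if $\lambda_H(u,v)\ge r(u,v)$ for all terminals $u,v$.

Every solution is a feasible network. Conversely, replacing the edges of a feasible network by shortest paths gives a solution of the same cost. So the cheapest feasible network costs $\opt$. Feasibility is preserved when we move a junction, identify a junction with another vertex, or {\em reroute} an edge $uv$ through a vertex $x$, that is, replace it by $ux$ and $xv$. Loops are always discarded.

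A set $J$ of junctions in a feasible network is {\em reduced} if every member has degree three and no edge with an end in $J$ can be deleted without losing feasibility. If all members of $J$ have degree at most three, we can {\em reduce} $J$ by repeatedly deleting superfluous edges at $J$, deleting isolated members and suppressing members of degree two. This moves no vertex and does not raise the cost.

The next lemma is a local form of the fact that minimal networks have few Steiner points; compare Jord\'an~\cite{Jordan}.

\begin{lemma}[Sparsity]\label{lem:sparse}
If $J$ is reduced, then $|X|\le 2k|\Gamma(X)|$ for every $X\subseteq J$.
\end{lemma}

\begin{proof}
For $S\subseteq V(H)$, let $r(S)$ be the largest requirement of a pair separated by $S$, or zero if there is none. Call $S$ {\em tight} if $|\delta(S)|=r(S)$. Every edge at $J$ lies in a tight cut. By Jain's uncrossing lemma~\cite{Jain}, the incidence vectors of the cuts of a maximal laminar family $\mathcal L$ of tight sets span those of all tight cuts. Hence every edge at $J$ lies in the cut of a member of $\mathcal L$.

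Let $X\ne\emptyset$ and $U=\Gamma(X)$. Then $U\ne\emptyset$, since otherwise the edges at $X$ would be superfluous. Let $H_X$ be the graph on $X\cup U$ formed by the edges at $X$. Consider the trace $Y=S\cap(X\cup U)$ of a set $S\in\mathcal L$. Its cut in $H_X$ has at most $k$ edges. Changing $S$ inside $X$ does not change $r(S)$, so
\begin{equation}\label{eq:mincut}
\text{$Y$ has the smallest cut in $H_X$ among all sets that agree with it on $U$.}
\end{equation}
Fix $u_0\in U$. Replace each trace containing $u_0$ by its complement in $X\cup U$, and discard the traces with empty cut. We obtain a laminar family $\mathcal Y$ whose members satisfy~\eqref{eq:mincut} and whose cuts cover $E(H_X)$. By~\eqref{eq:mincut}, each member meets $U$.

We claim that no two members agree on $U$. Otherwise, choose such a pair $Y\subsetneq Y'$ with $Y'\setminus Y$ minimal. Suppose an edge has both ends in $Y'\setminus Y$. Some $Y''\in\mathcal Y$ contains exactly one of them, so $Y''\subsetneq Y'$. Since $Y''$ meets $U$, it meets $Y$, so $Y\subsetneq Y''$. This contradicts the choice of the pair. Thus each of the three edges at a vertex $v\in Y'\setminus Y$ goes into $Y$ or leaves $Y'$. If two go into $Y$, then $Y+v$ violates~\eqref{eq:mincut} for $Y$. If two leave $Y'$, then $Y'-v$ violates it for $Y'$. The claim follows.

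A laminar family on $U$ has at most $2|U|$ nonempty members. Therefore $|X|\le|E(H_X)|\le k|\mathcal Y|\le2k|U|$.
\end{proof}

The {\em height} $\hgt(v)$ of a vertex of a network is its distance to the nearest terminal.

\begin{corollary}\label{cor:height}
There is an optimal network whose junctions have degree three and positive height, and satisfy $\sum_v\hgt(v)\le2k\,\opt$.
\end{corollary}

\begin{proof}
Start with any optimal network. Replace each junction of degree $m\ge4$ by paths $P_1,\dots,P_m$ of $m-1$ vertices each, all at the same location. Attach the $i$th edge of the junction to an end of $P_i$. Join every two of the paths by an edge, using each new vertex once. A route that used the $i$th and $j$th edges can now pass through $P_i$ and $P_j$. So the network remains feasible and optimal, and all junctions have degree at most three. Reduce the set of all junctions.

Let $X_t$ be the set of junctions of height greater than $t\ge0$. Lemma~\ref{lem:sparse} gives $|X_t|\le2k|\delta(X_t)|$. An edge $uv$ lies in $\delta(X_t)$ for an interval of values $t$ of length $|\hgt(u)-\hgt(v)|\le d(u,v)$. Integrating over $t$ gives the bound. Finally, identify each junction of height zero with the terminal at its location.
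\end{proof}

\section{An algorithm for large vertex requirements}\label{sec:large}

We derive Theorem~\ref{thm:ratio} from Theorem~\ref{thm:main}. Let $Q$ be the set of vertices with nonzero requirement, and let $a$ be the smallest such requirement. Let $C_0$ be as in Theorem~\ref{thm:subset}. If $a<2C_0/\epsilon$, then $k<2RC_0/\epsilon$ and Theorem~\ref{thm:main} applies.

Otherwise, compute the subgraph $S$ of Theorem~\ref{thm:subset} for $Q$. By linear programming, find the cheapest fractional capacities on $S$ that allow a flow of value $r(u,v)$ for each pair separately. Round every capacity up.

To bound the cost, split off all non-terminals from an optimal solution by (W1). The resulting weighting of $Q$ meets the requirements and costs at most $\opt$. Routing it along shortest paths of $S$ shows that the linear program has value at most $(1+\epsilon)\opt$. All its cuts have capacity at least $a$, so $\st(Q)\le2\opt/a$ by (W2). Rounding therefore adds at most $c(S)\le2C_0\opt/a\le\epsilon\,\opt$. Rescaling $\epsilon$ completes the proof. This second case uses no bound on $R$.

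\section{A PTAS framework for survivable networks}\label{sec:framework}

We follow Klein's plan~\cite{Klein}: find a spanner, contract a cheap set of its edges, and solve the remaining instance of bounded treewidth.

\subsection{Structure Theorem}

Theorem~\ref{thm:subset} already provides paths between prescribed vertices. What is missing is a cheap set of places at which a solution may branch.

\begin{theorem}[Structure Theorem]\label{thm:structure}
Given a $K_h$-minor-free graph $G$ and a terminal set $Q$, one can efficiently find $Z\subseteq V(G)$ such that
\begin{itemize}
\item $\st(Q\cup Z)$ is at most a constant times $\st(Q)$, and
\item for any requirements of value at most $k$ on the pairs of $Q$, there is a feasible network of cost at most $(1+\epsilon)\opt$ whose junctions are located in $Q\cup Z$.
\end{itemize}
\end{theorem}

Applying Theorem~\ref{thm:subset} to $Q\cup Z$ and rescaling $\epsilon$ proves Theorem~\ref{thm:spanner}.

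Steiner forest is NP-hard already at treewidth three (see~\cite{BHM}), so the last stage must also approximate.

\begin{theorem}\label{thm:tw}
Given $\xi>0$ and an instance with requirements at most $k$ on a graph $G$ of treewidth at most $w$, one can find a solution of cost at most $\opt+\xi c(G)$ in time $f(w,k,\xi)\,|I|^{O(1)}$.
\end{theorem}

\subsection{Approximation scheme}

With pairwise requirements, $\st(Q)$ may be much larger than $\opt$. We split the terminals by prize-collecting clustering.

\begin{theorem}[Bateni, Hajiaghayi and Marx~{\cite[Section~3]{BHM}}]\label{thm:pc}
Given a graph with edge costs and vertex potentials $\phi_v\ge0$, one can find in polynomial time a forest $F'$ of cost at most $2\sum_v\phi_v$ with the following property. For every subgraph $L$ there is a vertex set $X$ with $\sum_{v\in X}\phi_v\le c(L)$ such that any two vertices outside $X$ that are connected in $L$ are connected in $F'$.
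\end{theorem}

\begin{enumerate}[Step 1:]
\item Find a 2-approximate Steiner forest $F$ for the pairs with positive requirement~\cite{GW}. Contract each tree $T$ of $F$ to a vertex of potential $kc(T)/\epsilon$, give all other vertices potential zero, and compute $F'$. Let $Q_1,Q_2,\dots$ be the terminal sets of the components of $F\cup F'$.
\item Let $S$ be the union of the spanners of Theorem~\ref{thm:spanner} for the sets $Q_i$. We show below that $c(S)\le C\,\opt$ for a constant $C\ge1$.
\item Apply Theorem~\ref{thm:contract} to $S$ with $p=\lceil kC/\epsilon\rceil$. Let $E_0$ be the cheapest of the $p$ sets.
\item Apply Theorem~\ref{thm:tw} with $\xi=\epsilon/C$ to $S/E_0$. A pair of contracted vertices receives the largest requirement between their members. Output the result together with $k$ copies of $E_0$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
All steps are efficient. Since $c(F)\le2\opt$, we have $\sum_i\st(Q_i)\le(2+4k/\epsilon)\opt$. This gives the constant $C$.

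Each pair with positive requirement lies in one $Q_i$. Let $\opt_i$ be the optimum for the pairs in $Q_i$. Let $H$ be an optimal solution, and apply Theorem~\ref{thm:pc} with $L$ the image of its edge set in $G/F$. Buying $k$ copies of each tree of $F$ in $X$ costs at most $\epsilon\,\opt$ and satisfies the pairs in those trees. The remaining pairs that lie in any one component of $H$ belong to a single $Q_i$, and we assign the component to that $Q_i$. Hence $\sum_i\opt_i\le(1+\epsilon)\opt$. It follows that $S$, and therefore $S/E_0$, supports a solution of cost at most $(1+\epsilon)^2\opt$.

The output is feasible, because a cut of $S$ either contains an edge of $E_0$ or is a cut of $S/E_0$. The copies of $E_0$ and the additive error in Step~4 each cost at most $\epsilon\,\opt$. Rescaling $\epsilon$ proves the theorem.
\end{proof}

\section{Proof of the Structure Theorem}\label{sec:structure}

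By Corollary~\ref{cor:height}, we can afford to move each junction by a small fraction of its height. We use this freedom to cut an optimal network into blocks that each live at one scale. Where the terminals near a block look like points on a line, the block needs no junctions. We show that the other places are rare, so that we can list locations for everything that might be built there. Cutting a solution into bounded pieces follows the spirit of Borchers and Du~\cite{BD}.

Let $\gamma$ be a power of $1/2$ that is smaller than $\epsilon/(\beta+k)$ by a sufficiently large absolute factor. Put
\[
M=2^{1/\gamma},\qquad \eta=\frac{\gamma^2}{160M}.
\]
A {\em scale} is a power of two $L\ge1$. At scale $L$ we write $\zeta=20\eta L$.

\subsection{Flat terminals}

Let $q$ be a terminal, and let $U$ be the set of terminals within distance $L$ of $q$. We call $q$ {\em flat at scale $L$} if there is $s\in U$ such that
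\begin{equation}\label{eq:flat}
d(u,u')\le|d(s,u)-d(s,u')|+\zeta\qquad\text{for all }u,u'\in U.
\end{equation}
This can be tested in polynomial time.

\begin{lemma}\label{lem:flatten}
Let $U$ and $s$ satisfy~\eqref{eq:flat}, and let $K$ be a set of junctions with $\Gamma(K)\subseteq U$. The junctions of $K$ can be identified with terminals of $U$ so that the cost grows by at most $\zeta$ times the number of edges at $K$.
\end{lemma}

\begin{proof}
Let $a_1<\dots<a_m$ be the values of $d(s,\cdot)$ on $U$. For $v\in K\cup U$, let $\psi(v)=\min\{d(s,v),a_m\}$; note that $a_1=0$. Draw one $\theta$ uniformly from $[0,1)$. Round each number $a_i+\tau(a_{i+1}-a_i)$ with $0\le\tau<1$ up to $a_{i+1}$ if $\tau>\theta$, and down to $a_i$ otherwise. This rounding is monotone, fixes every $a_i$ and preserves expectations. So the rounded values of $\psi(u)$ and $\psi(v)$ differ in expectation by $|\psi(u)-\psi(v)|\le d(u,v)$. Identify each junction with a terminal having its rounded value. By~\eqref{eq:flat}, the expected length of each edge grows by at most $\zeta$.
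\end{proof}

Let $N_L$ be a maximal set of terminals that are not flat at scale $L$ and are pairwise more than $4\eta L$ apart. If $N_L\ne\emptyset$, then two terminals are more than $\zeta$ apart, so $L\le\st(Q)/(20\eta)$. Thus only polynomially many scales matter.

The next lemma holds in every graph. It is in the spirit of Jones's traveling salesman theorem~\cite{Jones} and of the charging arguments for light spanners~\cite{BLW}.

\begin{lemma}\label{lem:count}
$\sum_L L\,|N_L|=O(\eta^{-3})\st(Q)$.
\end{lemma}

\begin{proof}
For this proof, subdivide $G$ so that every edge costs at most $\eta$. Let $\Phi(\rho)$ be the minimum cost of a tree that has a vertex within distance $\rho$ of every terminal. This function is nonincreasing, and $\Phi(0)=\st(Q)$. Fix $L$ and put $D=\Phi(\eta L)-\Phi(40L)$. We show that
\begin{equation}\label{eq:onescale}
L\,|N_L|=O(\eta^{-2})(D+L).
\end{equation}
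Over the relevant scales, the terms $D$ telescope to $O(\log(1/\eta))\st(Q)$ and the terms $L$ sum to $O(1/\eta)\st(Q)$. So~\eqref{eq:onescale} implies the lemma.

Let $T$ attain $\Phi(\eta L)$. If $T$ has no edge, then $|N_L|\le1$. Otherwise root $T$ at a leaf. Any connected subgraph that comes within $39L$ of every vertex of $T$ costs at least $c(T)-D$. We apply this observation to three modifications of $T$.

First partition the edges of $T$ into subtrees, called {\em pieces}. Repeatedly take a lowest vertex that has cost at least $4L$ below it, and remove as a piece a minimal set of its branches of total cost at least $4L$. Any leftover edges form a last piece. Every piece costs at most $9L$. Every piece except the {\em root piece}, which contains the edge at the root, costs at least $4L$. The {\em parent} of a non-root piece is the piece containing the edge above its top vertex.

Assign each point of $N_L$ to a piece with a vertex within $\eta L$ of it. These vertices are pairwise more than $2\eta L$ apart, so by~\eqref{eq:pack} each piece receives at most $9/\eta$ points. It suffices to show that $O(1+D/(\eta L))$ pieces receive a point.

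\medskip\noindent{\em Irregular pieces.}
Deleting all childless non-root pieces saves at least $4L$ for each. So at most $1+D/(4L)$ pieces are childless. Call a piece $P$ {\em regular} if it has a non-root parent $P^-$ and a child $P^+$, and each of $P^-,P,P^+$ has exactly one child. In a rooted tree with $\ell$ leaves, fewer than $\ell$ nodes have several children, and they have fewer than $2\ell$ children in total. Hence $O(1+D/L)$ pieces are irregular.

The {\em window} of a regular piece is $W(P)=P^-\cup P\cup P^+$. Its {\em ends} are the top $s$ of $P^-$ and the top $t$ of the child of $P^+$. Its other vertices are {\em interior}, and they lie in no piece outside the window. A window shares pieces with at most four others. So from any set of regular pieces we can keep a fifth whose windows are edge-disjoint.

\medskip\noindent{\em Bent pieces.}
Call a regular piece {\em bent} if $c(W(P))>d(s,t)+\eta L$. Replacing edge-disjoint windows of bent pieces by shortest paths between their ends saves $\eta L$ for each. Every deleted vertex is within $27L$ of an end. So at most $5D/(\eta L)$ pieces are bent.

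\medskip\noindent{\em Crowded pieces.}
Call a regular piece {\em crowded} if some path of length at most $2L$, its {\em link}, joins $P$ to a vertex $y_P$ of $T$ outside $W(P)$. Take $m$ crowded pieces with edge-disjoint windows, and select each independently with probability $1/2$. Call a selected piece {\em successful} if $y_P$ is not interior to the window of a selected piece. The vertex $y_P$ is interior to at most one of the $m$ windows, and not to its own. So some selection has at least $m/4$ successful pieces.

For each selected $P$, delete $P^-$ and $P^+$, keeping the vertices of $P$ and the ends of the window. Each selected piece is now a component of the remaining forest. The deleted pieces, viewed as edges between components, form a spanning tree on the components. The links of the successful pieces join distinct components and together touch at least $m/4$ components. So at least $m/8$ of them form an acyclic set. Add these links, and complete them to a spanning tree on the components by restoring deleted pieces. At least as many pieces stay deleted as links were added. We save at least $(m/8)(4L-2L)$, and every deleted vertex is within $9L$ of a remaining one. Hence $m\le4D/L$, and at most $20D/L$ pieces are crowded.

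\medskip\noindent{\em The other pieces.}
Suppose $q\in N_L$ is assigned to a regular piece $P$ that is neither bent nor crowded. Let $U$ be the set of terminals within $L$ of $q$. Each of them is within $\eta L$ of a vertex of $T$. That vertex is within $2L$ of $P$, so it lies in $W(P)$. Let $R$ be the $s$-to-$t$ path in $W(P)$. As $P$ is not bent, the rest of $W(P)$ costs at most $\eta L$. So every terminal of $U$ is within $2\eta L$ of $R$. If $y$ precedes $y'$ on $R$, then
\[
d(s,y)+d(y,y')+d(y',t)\le c(R)\le d(s,y')+d(y',t)+\eta L.
\]
With $\psi=d(s,\cdot)$, this gives $d(y,y')\le|\psi(y)-\psi(y')|+\eta L$. Consequently $d(u,u')\le|\psi(u)-\psi(u')|+9\eta L$ for all $u,u'\in U$. Let $s_0$ minimize $\psi$ on $U$. For $u\in U$, the number $d(s_0,u)-(\psi(u)-\psi(s_0))$ lies in $[0,9\eta L]$. So $s_0$ satisfies~\eqref{eq:flat} and $q$ is flat, a contradiction. This proves~\eqref{eq:onescale}.
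\end{proof}

\subsection{Pinned parts}

Fix a scale $L$ with $N_L\ne\emptyset$. Take the ordered partition of Theorem~\ref{thm:wcol} with $\rho=\zeta$, and choose an arbitrary {\em center} in each part. Write $\Reach$ for $\Reach_{4L}$, and let the constant $\kappa$ bound its size.

{\em Pin} every part that meets $N_L$. Then, as long as some unpinned part belongs to $\Reach(X)$ for more than $2\kappa$ pinned parts $X$, pin it too. This is a metric version of the projection closure of Drange et al.~\cite{Drange}. Suppose $a$ parts are pinned initially and $b$ are added. Counting pairs $(X,Y)$ of pinned parts with $Y\in\Reach(X)$ gives $2\kappa b\le\kappa(a+b)$. So at most $2|N_L|$ parts are pinned.

Let $\mathcal Y_L$ be the union of $\Reach(X)$ over the pinned parts $X$. For $Y\in\mathcal Y_L$, let $\mathcal A(Y)$ consist of the pinned parts in $\Reach(Y)$ and, if $Y$ is unpinned, also the pinned parts $X$ with $Y\in\Reach(X)$. Then
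\[
|\mathcal Y_L|\le2\kappa|N_L|,\qquad|\mathcal A(Y)|\le3\kappa.
\]
Let $G_L$ be $G$ with the pinned parts deleted. A vertex $u$ of $G_L$ {\em sees} a pinned part if some path of length at most $2L$ from $u$ ends in that part and otherwise lies in $G_L$.

\begin{lemma}\label{lem:see}
For each vertex $u$ of $G_L$ there is $Y\in\mathcal Y_L$ such that $\mathcal A(Y)$ contains all parts that $u$ sees.
\end{lemma}

\begin{proof}
We may assume that $u$ sees some part. Choose one path for each seen part, and let $B$ be the union of these paths without their last vertices. Let $Y$ be the earliest part meeting $B$; it is unpinned. Each seen part $X$ is joined to $Y$, and to every other seen part, by a path of length at most $4L$ through $B$. So $X\in\Reach(Y)$ if $X$ precedes $Y$, and $Y\in\Reach(X)$ otherwise.

If the second case occurs at all, then $Y\in\mathcal Y_L$ and $\mathcal A(Y)$ contains every seen part. If it does not, the seen parts precede all parts meeting $B$. Then the latest seen part $X$ has all seen parts in $\Reach(X)$, hence in $\mathcal A(X)$.
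\end{proof}

\subsection{Candidate locations}

A {\em pattern} is a multigraph with {\em fixed} vertices, which have prescribed locations, and {\em free} vertices. We require that the free vertices induce a connected graph, that every edge has a free end, and that some edge has a fixed end. A {\em placement} gives locations to the free vertices, and its cost is the total edge length. Trying all placements would not be efficient. We instead adapt the method used for subgraph isomorphism in sparse graphs~\cite{NO}.

\begin{lemma}\label{lem:place}
Let a pattern have $m$ edges, and let $\Lambda>\zeta$, where $m$ and $\Lambda/\zeta$ are bounded by constants. If some placement costs at most $\Lambda$, then one can efficiently find a placement whose cost exceeds the minimum by at most $\zeta$.
\end{lemma}

\begin{proof}
Take a new partition from Theorem~\ref{thm:wcol}, with $\rho=\zeta/(4m)$, and choose a center in each part. Subdivide each edge between free vertices by a new free vertex. A placement of the subdivided pattern yields a placement of the original one that costs no more. We place free vertices only at centers, so we assign parts to them.

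For a connected set $K$ of free vertices, let $\Gamma'(K)$ be the set of free vertices in $\Gamma(K)$. An assignment $\pi$ of parts to $\Gamma'(K)$ is {\em local} if its image lies in $\Reach_\Lambda(Y)$ for some part $Y$. The number of local assignments is at most a constant times $|V(G)|$. Put $\val(K,\pi)=\infty$ if $\pi$ is not local. Otherwise let $\val(K,\pi)$ be the minimum, over $v\in K$ and parts $Y$, of
\[
\bigl(\text{length of the edges from $v$ to $\Gamma(K)$, with $v$ at the center of $Y$}\bigr)+\sum_{K'}\val(K',\pi').
\]
Here $K'$ ranges over the components of $K-v$, and $\pi'$ is the restriction of $\pi\cup\{v\mapsto Y\}$ to $\Gamma'(K')$. The table can be filled efficiently, and every finite entry is the cost of the edges at $K$ in an actual placement. We return the entry for the set of all free vertices.

Consider an optimal placement, and fix a shortest path for each edge. Put each subdividing vertex on its path, in the earliest part that the path meets. Every edge between free vertices now has a path whose earliest part is the part of one of its ends. Run the recursion with these parts, always choosing $v\in K$ in the earliest part. For each set $K$ that arises, no part of a vertex in $K$ precedes the part of a vertex $w\in\Gamma'(K)$. Fix $v\in K$. A path of the pattern from $v$ through $K$ to $w$ gives a walk in $G$ of length at most $\Lambda$ whose earliest part is that of $w$. So all assignments that arise are local. Moving the free vertices to centers adds at most $2\rho$ to each of at most $2m$ edges, which is $\zeta$ in total.
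\end{proof}

We can now define $Z$. For each scale $L$ with $N_L\ne\emptyset$, put the centers of the pinned parts into $Z$. Let $\Lambda=72k\kappa L$. For each $Y\in\mathcal Y_L$, consider every pattern whose fixed vertices are the centers of the parts in $\mathcal A(Y)$ and which has at most $6k\kappa$ free vertices, all of degree three. Run the algorithm of Lemma~\ref{lem:place}. If it returns a placement of cost at most $\Lambda+\zeta$, put its locations into $Z$.

This is efficient, and the number of vertices added at scale $L$ is at most a constant times $|N_L|$. The center of an initially pinned part is within $\zeta$ of a terminal. The center of any other pinned part is within $4L+2\zeta$ of a center pinned before it. Every location from a placement is within $\Lambda+\zeta$ of a pinned center. So connecting these vertices to $Q$ costs at most a constant times $L|N_L|$. Lemma~\ref{lem:count} now gives the first assertion of Theorem~\ref{thm:structure}.

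\subsection{Construction of a new solution}

Fix the requirements and start from the network of Corollary~\ref{cor:height}. For each vertex $v$, let $t(v)$ be a nearest terminal. A {\em block} is a component of the subgraph induced by the junctions. We modify the network in five steps. Heights always refer to the initial locations, and each original junction keeps degree three until it disappears or the last step begins.

\subsubsection{Band}

Draw $\theta$ uniformly from $[0,1)$ and give each junction $v$ the band $\lfloor\gamma\log_2\hgt(v)+\theta\rfloor$. If an edge $uv$ joins junctions in different bands and $\hgt(u)\le\hgt(v)$, reroute it through $t(u)$.

The heights within a block now differ by a factor less than $M$. Let $b$ be the least power of two that is at least every height in the block, and put $\Delta=b/\gamma$ and $L=4\Delta$. Each junction $v$ of the block keeps these parameters when the block is later split. We have
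\begin{equation}\label{eq:zeta}
\hgt(v)\le b,\qquad\zeta=20\eta L=\frac{\gamma b}{2M}\le\gamma\hgt(v).
\end{equation}

\subsubsection{Sever}

To {\em sever} an edge $uv$ at a block is to replace it by the path $u,t(u),t(v),v$. This adds at most $2\hgt(u)+2\hgt(v)\le4b$ to the cost.

First sever every edge at a block that is longer than $\Delta$. Then, for each block, draw a partition of $G$ from Theorem~\ref{thm:kpr} with diameter $\Delta$. Sever every edge between two junctions of the block whose locations are separated. Afterwards, the junctions of a block are pairwise within $\Delta$, and all edges at the block have length at most $\Delta$.

\subsubsection{Flatten}

For a block $K$, let $Q_K=\Gamma(K)\cup\{t(v):v\in K\}$. These terminals are pairwise within $3\Delta\le L$. If one of them is flat at scale $L$, eliminate $K$ by Lemma~\ref{lem:flatten}.

\subsubsection{Anchor}

Let $K$ be a remaining block. No member of $Q_K$ is flat, so each is within $4\eta L\le\zeta$ of $N_L$. We use the pinned parts of scale $L$.
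\begin{enumerate}[(a)]
\item Fix a shortest path for each edge inside $K$, and call the edge {\em clear} if this path lies in $G_L$. Draw a partition from Theorem~\ref{thm:kpr} with diameter $\Delta$ in each component of $G_L$. Sever every clear edge whose ends are separated.
\item Every edge leaving $K$ ends in $Q_K$. Reroute it through a point of $N_L$ within $\zeta$ of that end, and fix a shortest path for the new edge at $K$. This path has length at most $\Delta+\zeta\le L$ and ends in a pinned part.
\item Create a new junction, called an {\em anchor}, at the center of each pinned part. Every edge at $K$ that is not clear has a fixed path of length at most $L$ that meets a pinned part. For each end $u\in K$ of such an edge, reroute the edge through the anchor of the first pinned part on the path from $u$. An edge with both ends in $K$ visits its two anchors in the order of its path. A junction of $K$ located in a pinned part is now adjacent only to the anchor of that part, and we identify the two.
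\end{enumerate}

Call a component of what remains of $K$ a {\em fragment}, and let $u_0$ be one of its junctions. The edges inside the fragment are clear and were not severed, so all its junctions are within $\Delta$ of $u_0$ in $G_L$. Every neighbor of the fragment is an anchor. Its part is reached from some junction of the fragment by a path of length at most $L$ through $G_L$, so $u_0$ sees that part. By Lemma~\ref{lem:see}, all neighbors of the fragment are anchors of parts in a single set $\mathcal A(Y)$.

\subsubsection{Restructure}

Let $J$ be the union of all fragments, and reduce $J$. Each component $X$ of the reduced set lies in an old fragment and has its neighbors among those of that fragment. Thus $|\Gamma(X)|\le3\kappa$, and Lemma~\ref{lem:sparse} gives $|X|\le6k\kappa$. So the edges at $X$ form one of the patterns used to define $Z$.

The junctions of $X$ are within $L$ of $u_0$, and its anchors are within $2L+\zeta\le3L$ of $u_0$. The current placement therefore has at most $18k\kappa$ edges of length at most $4L$, and costs at most $\Lambda$. Move the junctions of $X$ to the placement computed for this pattern. All junctions, including the anchors, are now located in $Z$.

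\subsection{Analysis of connectivity}

Every step reroutes edges, moves junctions, identifies junctions with other vertices, or reduces a set of junctions. Each of these operations preserves feasibility, so the final network is feasible.

\subsection{Analysis of cost increase}

In {\em Band}, an edge $uv$ with $\hgt(u)\le\hgt(v)$ is rerouted with probability at most
\[
\gamma\log_2\frac{\hgt(v)}{\hgt(u)}\le\frac{2\gamma\,d(u,v)}{\hgt(u)},
\]
at an extra cost of at most $2\hgt(u)$. So the expected cost grows by a factor at most $1+4\gamma$.

Severing an edge longer than $\Delta$ adds at most $4b=4\gamma\Delta$, which gives another factor $1+4\gamma$. Each of the two random partitions severs an edge $uv$ with probability at most $\beta d(u,v)/\Delta$. For the second one, note that the ends of a clear edge have the same distance in $G_L$ as in $G$. So each partition contributes a factor at most $1+4\beta\gamma$ in expectation.

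The remaining costs are charged to junctions. {\em Flatten} adds at most $3\zeta$ per eliminated junction. Parts (b) and (c) of {\em Anchor} each add at most $2\zeta$ per edge end in $K$, hence at most $12\zeta$ per junction together. {\em Restructure} adds at most $\zeta$ per component $X$. By~\eqref{eq:zeta} and Corollary~\ref{cor:height}, these costs total at most $13\gamma\sum_v\hgt(v)\le26k\gamma\,\opt$.

For some outcome of the random choices, the final cost is therefore at most
\[
(1+4\gamma)^2(1+4\beta\gamma)^2(1+26k\gamma)\,\opt\le(1+\epsilon)\opt.
\]
This proves Theorem~\ref{thm:structure}. The random choices occur only in the analysis, and $Z$ does not depend on them.

\section{Dynamic Program}\label{sec:dp}

We now prove Theorem~\ref{thm:tw}. We may assume that $G$ is connected and simple, with $n\ge2$ vertices. No edge needs more than $k$ copies, so $\opt\le kc(G)$. In this section constants depend on $w$, $k$ and $\xi$. A {\em demand of level $j$} is a pair with requirement $j\ge1$.

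The difficulty is to record which $j$-class serves each demand that crosses a separator. We describe this by a few balls, as Bateni, Hajiaghayi and Marx~\cite{BHM} do for Steiner forest. Following Feldmann and Lampis~\cite{FL}, we draw their centers from a set of logarithmic size. Guessing the connectivity supplied by the rest of the graph is an idea of Chalermsook et al.~\cite{CDELV}.

\subsection{The guiding tree}

Compute a binary tree decomposition with bags of size at most $\omega=3w+3$ and depth $O(\log n)$~\cite{BH}. Create an {\em item} for each edge of $G$ and for each end of each demand. Hang each item below a bag containing its vertices, using balanced binary trees, and remove unneeded nodes. We obtain a binary tree with $D=O(\log n)$ layers whose leaves are the items.

For a node $x$, let $G_x$ be the graph formed by the items below $x$, and let $V_x$ be its vertex set. Let $V^x$ be the vertex set of the other items. The {\em boundary} $B_x=V_x\cap V^x$ has at most $\omega$ vertices. A demand is {\em active} at $x$ if exactly one of its two items is below $x$; that item gives its {\em inner end}.

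Consider a multi-subgraph $H$, and let $H_x$ be its part in $G_x$. All cut values below are truncated at $k$, and an empty minimum equals $k$. For $A\subseteq B_x$ and $u\in V_x$, define
\begin{align*}
g_x(A)&=\min\{|\delta_{H_x}(S)|:S\subseteq V_x,\ S\cap B_x=A\},\\
\pi_{x,u}(A)&=\min\{|\delta_{H_x}(S)|:S\subseteq V_x,\ S\cap B_x=A,\ u\in S\}.
\end{align*}
Define $o_x$ like $g_x$, using $V^x$ and the edges of $H$ outside $H_x$. We call $\pi_{x,u}$ the {\em profile} of $u$ at $x$. There are at most $\tau=(k+1)^{2^\omega}$ possible profiles.

\begin{lemma}\label{lem:fewclasses}
If $H$ is feasible, the inner ends of the level-$j$ demands active at $x$ lie in at most $\tau$ $j$-classes.
\end{lemma}

\begin{proof}
For $v\in V^x$, the truncated value of $\lambda_H(u,v)$ depends on $u\in V_x$ only through its profile. So if $u$ is the inner end of a demand $uv$ of level $j$, every vertex with the profile of $u$ lies in the $j$-class of $v$.
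\end{proof}

\subsection{Structure of solution}

Distinct $j$-classes may be connected through the same edges. Nevertheless, we can afford a separate tree for each.

\begin{lemma}\label{lem:classtrees}
For every multi-subgraph $H$ and every $j\ge1$, the $j$-classes $A$ of $H$ satisfy $\sum_A\mst(A)\le4c(H)$.
\end{lemma}

\begin{proof}
We prove this for every weighting $x$ in which each value $\lambda_x(u,v)$ is at least $j$ or at most $j-1$, by induction on the number of classes. Some class $A$ has $x(\delta(A))\le j-1$. Indeed, the classes are the components of a Gomory--Hu tree after its edges of value at most $j-1$ are deleted, and we take a component incident with at most one deleted edge.

Partition $A$ into nonempty sets $A_1,A_2$. Let $p_i$ be the capacity from $A_i$ to the outside of $A$, with $p_1\le p_2$, and let $y$ be the capacity between $A_1$ and $A_2$. Then $p_1\le(j-1)/2$ and $y\ge j-p_1$. Hence $y\ge j/2$ and $y\ge p_1+1$.

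Multiply the capacities inside $A$ by $1-1/j$. By the first inequality and (W2), this saves at least $\mst(A)/4$. By the second, $(1-1/j)y\ge p_1$. So if a cut splits $A$ into $A_1$ and $A_2$, moving $A_1$ to the side of $A_2$ does not increase it. The values of $\lambda$ between points outside $A$ are therefore unchanged. Split off the points of $A$ by (W1) and apply induction.
\end{proof}

Choose $\mu\le\xi/(4k^3+k^2\tau)$ with $1/\mu$ an integer, and put $\rho_x=\mu c(G_x)/D$. For each node $x$ and level $j$, let $R_{x,j}$ be a maximal set of inner ends of active level-$j$ demands that are pairwise more than $\rho_x$ apart. Give each such demand a {\em representative} in $R_{x,j}$ within $\rho_x$ of its inner end. Every component of $G_x$ that contains an inner end meets $B_x$. So~\eqref{eq:pack} gives $|R_{x,j}|\le\omega+2D/\mu$.

A {\em ball list} for $(x,j)$ is a sequence of at most $2\tau/\mu$ sets of the form $\{u\in R_{x,j}:d(u,p)\le t\}$, with $p\in R_{x,j}$, that covers $R_{x,j}$. It divides the active level-$j$ demands into {\em groups}, according to the first ball containing their representative. There are at most $(|R_{x,j}|^2+1)^{2\tau/\mu}$ ball lists. A solution {\em conforms} if for every $(x,j)$ there is a ball list each of whose groups lies in one $j$-class.

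\begin{lemma}\label{lem:conform}
Some feasible conforming solution costs at most $\opt+\xi c(G)$.
\end{lemma}

\begin{proof}
Let $H$ be optimal. We add edges in two rounds.

For each $j$, call two $j$-classes $A,A'$ of $H$ {\em close} if $d(A,A')\le\mu\min\{\mst(A),\mst(A')\}$. Take a spanning forest of the closeness graph, and for each of its edges buy $k$ copies of a shortest path between the two classes. Root the forest and charge each path to the child class. By Lemma~\ref{lem:classtrees}, the cost over all levels is at most $4k^2\mu\,\opt\le4k^3\mu c(G)$. Close classes now lie in a common $j$-class.

Next consider each $(x,j)$ in turn. While the inner end of an active level-$j$ demand is not in the current $j$-class of its representative, buy $k$ copies of a shortest path between them. Each purchase merges two of the classes counted in Lemma~\ref{lem:fewclasses}, so there are at most $\tau$ purchases. Since $\sum_xc(G_x)\le Dc(G)$, this round costs at most $k^2\tau\mu c(G)$.

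Let $H'$ be the result, with multiplicities capped at $k$. It is feasible and obeys the cost bound. To see that it conforms, fix $(x,j)$. Let $A_1,A_2,\dots$ be the at most $\tau$ $j$-classes of $H$ that meet $R_{x,j}$, in increasing order of $\mst$. In each $A_i\cap R_{x,j}$ take a maximal set of points pairwise more than $\mu\mst(A_i)$ apart. By~\eqref{eq:pack} it has at most $2/\mu$ points. List the balls of radius $\mu\mst(A_i)$ around these points, in increasing order of $i$. This is a ball list.

The first ball containing a representative $u\in A_i$ has its center in some $A_{i'}$ with $i'\le i$. Then $A_i$ and $A_{i'}$ are equal or close, so $u$ and that center lie in one $j$-class of $H'$. By the second round, so do the demands that $u$ represents.
\end{proof}

\subsection{The dynamic programming table}

Let $x$ have children $y$ and $z$, and put $B=B_y\cup B_z$. Then $B_x\subseteq B$, and any two of $V_y,V_z,V^x$ meet only in $B$. Fixing the intersection $A'$ of a cut side with $B$ gives
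\begin{align}
g_x(A)&=\min_{A'\subseteq B,\ A'\cap B_x=A}\ g_y(A'\cap B_y)+g_z(A'\cap B_z),\label{eq:g}\\
o_y(A)&=\min_{A'\subseteq B,\ A'\cap B_y=A}\ g_z(A'\cap B_z)+o_x(A'\cap B_x),\label{eq:o}
\end{align}
and symmetrically for $o_z$. Replacing $g_y$ in~\eqref{eq:g} by a profile $\pi$ at $y$ gives the profile of the same vertex at $x$, which we call the {\em lift} of $\pi$. If $u\in V_y$ has profile $\pi$ at $y$ and $v\in V_z$ has profile $\pi'$ at $z$, then the truncated value of $\lambda_H(u,v)$ is
\begin{equation}\label{eq:lambda}
\lambda(\pi,\pi')=\min_{A'\subseteq B}\ \pi(A'\cap B_y)+\pi'(B_z\setminus A')+o_x(A'\cap B_x).
\end{equation}

\subsubsection{Configurations}

A {\em configuration} at $x$ is a tuple $(g_x,o_x,P_x,\sigma_x)$. Here $g_x$ and $o_x$ map subsets of $B_x$ to $\{0,\dots,k\}$, and $P_x$ is a set of profiles. The map $\sigma_x$ sends the active demands to $P_x$. For each level, it must be constant on the groups of some ball list.

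At a leaf, $g_x$ and $P_x$ must be the true function and the true set of profiles, for some multiplicity in $\{0,\dots,k\}$ if the item is an edge. If the item is an end of a demand, $\sigma_x$ must give the profile of that end. At the root the boundary is empty and $o_x=0$. Configurations at $x$ and its children $y,z$ are {\em consistent} if the following hold, also with $y$ and $z$ exchanged.
\begin{enumerate}[(i)]
\item Equations~\eqref{eq:g} and~\eqref{eq:o} hold, and $P_x$ is the set of lifts of the members of $P_y$ and of $P_z$.
\item If a demand $e$ of level $j$ is active at $y$ and $x$, then $\sigma_x(e)$ is either the lift of $\sigma_y(e)$ or the lift of some $\pi'\in P_z$ with $\lambda(\sigma_y(e),\pi')\ge j$.
\item If a demand $e$ of level $j$ is active at $y$ and $z$, then $\lambda(\sigma_y(e),\sigma_z(e))\ge j$.
\end{enumerate}

\subsubsection{Filling the table and running time}

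For each node and configuration, the table stores the minimum cost of edge multiplicities in a consistent extension to the subtree. At a leaf we try all multiplicities. At an internal node we minimize the sum of the children's entries over consistent pairs. We return the solution of the cheapest entry at the root.

A node has at most $a(\log 2n)^{a}$ configurations for some constant $a$, and this is at most a constant times $n$. Consistency can be tested in a constant times polynomial time. So the running time is $f(w,k,\xi)\,|I|^{O(1)}$.

\subsection{Correctness}

Consider a consistent choice of configurations, and let $H$ be given by its multiplicities. By (i), induction from the leaves shows that all $g_x$ and $P_x$ are the true values for $H$. Induction from the root then shows the same for all $o_x$. By (ii) and~\eqref{eq:lambda}, the following invariant passes from children to parents: if $e$ is active at $x$ and has level $j$, then $\sigma_x(e)$ is the profile of a vertex of $V_x$ in the $j$-class of the inner end of $e$. At the lowest common ancestor of the two items of $e$, condition (iii) shows that its ends lie in one $j$-class. So $H$ is feasible.

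Conversely, let $H'$ be the solution of Lemma~\ref{lem:conform}. Use the true values of $g_x$, $o_x$ and $P_x$. For each $j$-class $A$ of $H'$ that meets $V_x$, choose a {\em witness} in $A\cap V_x$. At a leaf the choice is arbitrary, and at an internal node we reuse the witness of a child that has one. Let $\sigma_x(e)$ be the profile of the witness of the $j$-class containing $e$, where $j$ is the level of $e$. Since $H'$ conforms, these are configurations. They are consistent, because witnesses of one $j$-class are joined by $j$ edge-disjoint paths. The returned solution therefore costs at most $c(H')\le\opt+\xi c(G)$. This proves Theorem~\ref{thm:tw} and completes the proof of Theorem~\ref{thm:main}.

\paragraph{Comments}
The natural final statement would be a PTAS for completely unrestricted requirements, and we have not proved it. Theorem~\ref{thm:ratio} allows $k$ to grow, but an instance may contain both very small and very large requirements. There the bound of Corollary~\ref{cor:height} and the price of the contracted edges both grow with $k$, while rounding a fractional solution is too expensive. Large pairwise requirements also remain open. Our running time is a larger polynomial than the $O(n\log n)$ of~\cite{BK}. Finally, rerouting buys edges repeatedly, so our methods do not apply to the strict version.

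\end{document}
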